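\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\uu}{\mathbf u}
\newcommand{\eps}{\varepsilon}

\title{The quaternion moat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that one cannot walk to infinity on the Hurwitz primes with
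steps of bounded length. More generally, if $F$ is an anisotropic
integral quadratic form in any number of variables, then the number of
prime factors of $F$ is unbounded along every infinite self-avoiding
lattice walk with bounded steps. In contrast with the Gaussian case, no
sieve by finitely many primes can give this conclusion. The proof
combines entropy estimates for a randomly sampled point of the walk with
the recently established zero-free half-plane for Dirichlet
$L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we settle the analogue for quaternions of the Gaussian
moat problem. By a \emph{$D$-walk} we mean a finite or infinite sequence
$z_0,z_1,\ldots$ of distinct lattice points with $|z_{t+1}-z_t|\le D$
for all $t$. The question is whether, for some $D$, there is an infinite
$D$-walk consisting of prime quaternions. We show that there is none,
and that the same is true of the points at which any anisotropic
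quadratic form takes prime or almost prime values.

\subsection{The Gaussian moat}
For the primes of $\Z[i]$ the question was raised by Gordon in 1962; see
Erd\H os \cite[p.~69]{Erdos77} and Gethner, Wagon and Wick \cite{GWW}.
Gethner and Stark \cite{GS} proposed to answer it by finding
\emph{periodic moats}, that is, by showing that no infinite $D$-walk
survives the removal of the multiples of finitely many primes. They did
this for $D\le2$. Vardi \cite{Vardi} related the problem to percolation,
and showed that a periodic moat bounds the lengths of all $D$-walks
uniformly.

In September 2026, OpenAI \cite{Moat} proved that periodic moats exist
for every $D$, thereby solving Gordon's problem. The result has since
been extended to quadratic fields by Popescu \cite{Popescu} and to
quadratic orders by Zhang \cite{Zhang}. These are the strongest results
that we have found in the literature, and all of them concern lattices
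of rank two.

\subsection{The quaternion moat}
A Hurwitz integer is a quaternion whose four coordinates all lie in $\Z$
or all lie in $\Z+\frac12$. It is prime precisely when its norm is a
rational prime. The moat problem for these primes was asked by O'Rourke
\cite{ORourke}. A version in three dimensions was proposed by Das
\cite{Das}, and Knill \cite{Knill} describes related experiments with
quaternion and octonion primes.

The method of periodic moats cannot solve this problem.

\begin{proposition}[Absence of periodic moats]\label{prop:noperiodic}
For every $y$ there is an infinite $2$-walk of Hurwitz integers whose
norms have no prime factor $p\le y$. If Dickson's prime tuples
conjecture holds, then there are arbitrarily long $2$-walks of Hurwitz
primes.
\end{proposition}

We must therefore sieve by primes that grow with the distance from the
origin, and we should expect a bound for the length of a walk to depend
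on that distance.

\subsection{Moats for quadratic forms}
An integral quadratic form $F$ on $\Z^d$ is \emph{anisotropic} if
$F(z)\ne0$ for all nonzero $z\in\Z^d$. Every definite form has this
property. Let $\omega(n)$ be the number of distinct primes dividing $n$,
with $\omega(0)=\infty$.

\begin{theorem}[Moats for anisotropic forms]\label{thm:main}
Fix an anisotropic integral quadratic form $F$ in $d\ge2$ variables, and
fix $D,K\ge1$ and $0<\eps<1$. If $R$ is sufficiently large, then every
$D$-walk in the set
\[
\cA(R):=\{z\in\Z^d:|z|\le R,\ \omega(F(z))\le K\}
\]
has fewer than $\exp\{(\log R)^\eps\}$ terms. In particular,
$\omega(F(z_t))$ is unbounded on every infinite $D$-walk.
\end{theorem}

The last assertion follows from the first because $|z_t|\le|z_0|+Dt$.

\begin{corollary}[The quaternion moat]\label{cor:main}
Fix $D\ge1$ and $\eps>0$, and join two Hurwitz primes when their
distance is at most $D$. Every component of this graph is finite. For
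large $R$, a component that meets the ball $|z|\le R$ has at most
$\exp\{(\log R)^\eps\}$ vertices.
\end{corollary}

Indeed, Theorem~\ref{thm:main}, applied to the norm form with $K=1$ and
with a smaller $\eps$, bounds the diameter of such a component. The same
conclusion holds for the points of $\Z^3$ with $x^2+y^2+z^2$ prime, for
the integral octonions of prime norm, and for the elements of prime
reduced norm in any order of a quaternion division algebra over $\Q$.

One recent result is essential to the proof: no Dirichlet $L$-function
vanishes in the half-plane $\operatorname{Re}s>7/8$. This is the main
theorem of the preprint \cite{QRH}, which is accompanied by a formal
verification. We use it only through Lemma~\ref{lem:char}. No theorem of
\cite{Moat} is assumed, but our argument owes its overall design to that
paper, as we explain in Section~\ref{sec:outline}.

The following table compares the known bounds for a $D$-walk in the ball
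of radius~$R$.

\medskip
\begin{center}
\begin{tabular}{lll}
\hline
Set & Periodic moats? & Number of terms\\
\hline
Gaussian primes & Yes \cite{Moat} & $O_D(1)$ \cite{Moat}\\
Hurwitz primes & No & $\le\exp\{(\log R)^{o(1)}\}$\\
$\omega(F(z))\le K$, $F$ anisotropic & Not in general &
$\le\exp\{(\log R)^{o(1)}\}$\\
\hline
\end{tabular}
\end{center}

\subsection{Open Problems}
\begin{enumerate}
\item Can the bound in Corollary~\ref{cor:main} be replaced by a power
of $\log R$?
\item How fast must the steps of an infinite walk on the Hurwitz primes
grow? The analogue of Vardi's conjecture \cite{Vardi} predicts the order
$(\log|z|)^{1/4}$.
\item Extend Theorem~\ref{thm:main} to anisotropic forms of higher
degree, such as the reduced norms of division algebras.
\end{enumerate}

\subsection{Plan of the paper}
Section~\ref{sec:background} contains the proof of
Proposition~\ref{prop:noperiodic} and an outline of the main argument,
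and Section~\ref{sec:prelim} records standard tools. In
Section~\ref{sec:geometry} we study the shape of a walk, and show by a
sieve that a walk in $\cA(R)$ cannot be confined to few parallel lines.
Section~\ref{sec:additive} gives a criterion for a distribution on
$\F_p^d$ to be almost invariant under a subspace. We apply it in
Section~\ref{sec:jumps} to a randomly chosen point of the walk.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:final}.

\section{Background and Further Remarks}\label{sec:background}

\subsection{Prime-producing polynomials}
Proposition~\ref{prop:noperiodic} comes from polynomials that, like
Euler's $m^2+m+41$, have no roots modulo small primes.

\begin{proof}[Proof of Proposition~\ref{prop:noperiodic}]
Choose a positive integer $A\equiv1\pmod4$ such that $-A$ is a quadratic
nonresidue modulo every odd prime $p\le y$. By the three squares theorem
we can write $A=a^2+b^2+c^2$. The quaternion $2m+ai+bj+ck$ has norm
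$4m^2+A$, which has no prime factor $p\le y$ for any integer $m$. This
proves the first assertion. It also shows that, for each $n$, the linear
polynomials $4X+1+4m^2$ $(0\le m<n)$ form an admissible system.
Dickson's conjecture gives a positive $X$ at which all of them are
prime, and we take $A=4X+1$.
\end{proof}

\subsection{Isotropic forms}
The hypothesis on $F$ cannot be dropped from Theorem~\ref{thm:main}. For
instance, $x_1x_4-x_2x_3$, the norm form of the split quaternion
algebra, equals $2$ at all the points $(1,m,0,2)$.

\subsection{The method}\label{sec:outline}
The steps of a walk that avoids the zeros of $F$ modulo $p$ reveal
something about its position modulo $p$. We shall show that the primes
in $(P,2P]$ force each step to carry $\gg1/\log P$ units of information.
These contributions have a divergent sum, whereas a bounded step has
bounded entropy.

This is the strategy of \cite{Moat}, which is in turn related to Tao's
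entropy decrement argument \cite{TaoChowla}. From \cite{Moat} we also
take the idea of sampling a fixed walk at a decreasing sequence of
scales by choosing an endpoint of a random difference. The same paper is
the source of the lists of candidate residues formed from repeated
continuations, and of the use of one final time for all ranges of
primes. Three further difficulties arise in our setting.

First, the claim about information is false for straight walks, as
Proposition~\ref{prop:noperiodic} shows. The entropy argument uses
primes smaller than $\log R$. We exclude nearly straight walks
beforehand, by a sieve of growing dimension with primes larger than
$(\log R)^{100}$ (Proposition~\ref{prop:width}).

Second, for $d\ge3$ the zeros of $F$ do not form a union of subgroups,
and a walk may spread out in different subspaces at different scales. We
show that a bounded sum of differences of the walk fills a box
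(Lemma~\ref{lem:box}). We then prove an entropy version of the principle
of Erd\H os \cite{Erdos36} that an additive basis is an essential
component (Lemma~\ref{lem:basis}).

Third, a quadric modulo $p$ may contain many of the points in a short
piece of the walk. We therefore test the walk at the leaves of a random
binary tree of times, in place of consecutive times
(Section~\ref{sec:trees}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The form $F$ and the numbers $d,D,K$ are fixed. Implied constants, and
the constants $c_i$ and $C_i$, may depend on them and on nothing else.
We write $\log_2R=\log\log R$. Let $\cB_P$ be the set of primes in
$(P,2P]$, and let $Q_P$ be their product. Put
\[
\langle x,y\rangle:=F(x+y)-F(x)-F(y),\qquad
\Delta(x,y):=\langle x,y\rangle^2-4F(x)F(y).
\]
Since $F$ is anisotropic, $\Delta(x,y)$ is not a square when
$x,y\in\Z^d$ are linearly independent. Otherwise it is zero.

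All random variables take finitely many values. We write $H$ for Shannon
entropy and $I$ for mutual information, and $(Z|G)$ for the conditional
law of $Z$ given $G$. The $\ell^1$ norm of a measure is $\|\cdot\|$. For
a subspace $V$ of $\F_p^d$, the uniform probability measure on $V$ is
$\uu_V$. If $Z\in\F_p^d$ has law $\nu$, its \emph{deficiency} along $V$
is
\[
\delta(Z,V)=\delta(\nu,V):=\log|V|-H(Z\mid Z\bmod V)
=H(\nu*\uu_V)-H(\nu).
\]

\subsection{Various inequalities}

\begin{lemma}[Character sums]\label{lem:char}
If the integer $\Delta$ is not a square and $x\ge2$, then
\[
\sum_{2<p\le x}\Big(\frac\Delta p\Big)\log p\ll x^{19/20}\log^2(2|\Delta|).
\]
\end{lemma}

\begin{proof}
The Kronecker symbol $\chi=(\frac{4\Delta}{\cdot})$ is a nonprincipal
character modulo $4|\Delta|$. By \cite[Theorem~1.1]{QRH}, $L(s,\chi)$
has no zero with $\operatorname{Re}s>7/8$. The explicit formula
\cite[\S\S19--20]{Dav} then bounds the sum by
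$O(x^{7/8}\log^2(4|\Delta|x))$.
\end{proof}

\begin{lemma}[Entropy inequalities; see \cite{GGMT,KV,TaoEntropy}]
\label{lem:entropy}
Let $U,U',Y$ be random variables, which in \textup{(a)} and
\textup{(b)} take values in an abelian group.
\begin{itemize}
\item[(a)] $H(U+U')\le H(U+Y)+H(U'-Y)-H(Y\mid U,U')$.
\item[(b)] If $U,U',Y$ are independent, then
$H(U+U'+Y)\le H(U+Y)+H(U'+Y)-H(Y)$.
\item[(c)] If $Y$ is a function of $U$ and also of $U'$, then
$H(Y)\le H(U)+H(U')-H(U,U')$.
\end{itemize}
\end{lemma}

No independence is needed in (a), since
$H(U+Y,U'-Y)=H(U+U')+H(U+Y\mid U+U')$. The deficiency is nonnegative,
invariant under translation of $Z$, and increasing in $V$. By (b) and
the chain rule, respectively, we have
\begin{gather}
\delta(Z,V+V')\le\delta(Z,V)+\delta(Z,V'),\label{eq:subadd}\\
\delta(Z,V)\le\E\,\delta((Z|G),V)\le\delta(Z,V)+I(Z;G).\label{eq:cond}
\end{gather}
We also use Pinsker's inequality: the square of the $\ell^1$ distance
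between two laws is at most twice their relative entropy.

An \emph{$M$-selection} from $\cB_P$ is a sequence $J=(q_1,\ldots,q_j)$
of independent uniform elements of $\cB_P$, whose length $j$ is chosen
uniformly from $\{0,\ldots,M-1\}$.

\begin{lemma}[Pinning; cf.\ \cite{Montanari,RT}]\label{lem:pin}
Let $U,W$ be random variables, and let $U_q$ $(q\in\cB_P)$ be functions
of $U$. Averaging over a uniform $p\in\cB_P$ and an independent
$M$-selection $J$, we have
\[
\E_{p,J}\,I\big(U_p;W\mid(U_q)_{q\in J}\big)\le I(U;W)/M.
\]
\end{lemma}

\begin{proof}
Regard $p$ as $q_{j+1}$ and sum over $j$. By the chain rule, $M$ times
the left side is the average of $I(U_{q_1},\ldots,U_{q_M};W)$.
\end{proof}

\section{The shape of a walk}\label{sec:geometry}

\subsection{Boxes and quadrics}

\begin{lemma}[Sums of differences fill a box]\label{lem:box}
There is a constant integer $k$ with the following property. For every
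$D$-walk $\Gamma=\{z_0,\ldots,z_T\}$ with $T\ge1$ there are vectors
$v_1,\ldots,v_s\in\Z^d$ and integers $N_1\ge\cdots\ge N_s\ge1$ such that
\[
\Gamma-\Gamma\subset B:=\Big\{\sum_jn_jv_j:n_j\in\Z,\ |n_j|\le N_j\Big\},
\]
and every element of $B$ is a sum of $k$ elements of $\Gamma-\Gamma$.
The $v_j$ are linearly independent modulo every prime exceeding a
constant. Moreover, $N_j|v_j|\ll T$ and $N_1\gg T^{1/d}$.
\end{lemma}

\begin{proof}
Let $\cL$ be the lattice generated by the steps $z_{t+1}-z_t$. The set
of steps, and hence $\cL$, has only $O(1)$ possibilities. Let $\cK$ be
the convex hull of $\Gamma-\Gamma$. By the discrete John theorem
\cite[Lemma~3.36]{TV}, there is a box $B$ with linearly independent
generators $v_j\in\cL$ such that
$\cL\cap\cK\subset B\subset\cL\cap C\cK$, where $C$ is an integer
depending only on $d$. As $B$ contains the steps, the $v_j$ form a basis
of $\cL$ and all $N_j\ge1$. This also gives their independence modulo
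large primes.

Let $x\in B$. By Carath\'eodory's theorem, $x$ is a sum of $O(1)$
vectors $\pm\lambda(z_b-z_a)$ with $a<b$ and $0\le\lambda\le1$. A
theorem of Stromquist and Woodall \cite{SW} states that, given $n$
nonatomic probability measures on an interval, some union of at most $n$
subintervals has measure $\lambda$ for all of them. For each step $h$
used between times $a$ and $b$, take the normalized Lebesgue measure on
the union of those $[t,t+1]\subset[a,b]$ for which $z_{t+1}-z_t=h$.
Integrating the velocity of the polygonal path over the resulting set,
we see that $\lambda(z_b-z_a)$ is a sum of $O(1)$ chords of that path.

Now round the endpoints of these chords to integer times. This expresses
$x$ as a sum of $O(1)$ elements of $\Gamma-\Gamma$ and a bounded error.
The error lies in $\cL$, so it is a sum of $O(1)$ steps and their
negatives. Since $0\in\Gamma-\Gamma$, the number of summands can be made
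equal to a constant $k$. The last two estimates follow from
$N_jv_j\in B$ and $|B|>T$.
\end{proof}

We fix one such box for each walk, and one representation of each of its
elements. A box is always understood to come with its $v_j$ and $N_j$.

\begin{lemma}[Points on a quadric]\label{lem:quadric}
Put $c_1:=(d+1)^{-d}$. Let $p$ be a large prime, $u\in\F_p^d$ and
$b\in\F_p$. A $D$-walk with $T\le p^{1/3}$ terms contains
$O(T^{1-c_1})$ points $z$ with $F(z+u)\equiv b\pmod p$.
\end{lemma}

\begin{proof}
Let $E$ be any set of $\lambda T\ge2$ such points, listed in the order
of the walk. At least $\lambda T/4$ pairs of consecutive points of $E$
are at most $4/\lambda$ steps apart. Hence there is a vector $h\ne0$ for
which $E':=\{z\in E:z+h\in E\}$ has $\gg\lambda^{d+1}T$ elements. For
$z,z'\in E'$ we have $\langle z-z',h\rangle\equiv0\pmod p$. This integer
is $O(T^2)$, so it is zero. Thus $\langle\cdot,h\rangle$ is constant on
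$E'$. It is not constant on $E$, because $\langle h,h\rangle=2F(h)\ne0$.
So $E'$ has smaller affine dimension than $E$. After at most $d$
repetitions we reach a single point, and therefore
$\lambda^{(d+1)^d}T\ll1$.
\end{proof}

\subsection{Random trees of times}\label{sec:trees}
Fix an integer $C_1\ge2^{40}$ with $C_1^{c_1}\ge4$. Take a complete
binary tree with root at height $n$ and $2^n$ leaves at height $0$.
Label each edge between heights $i$ and $i-1$ by an independent uniform
element of $\{1,\ldots,C_1^i\}$. Attach a given time $t$ to the root. To
any other vertex attach $t$ plus the sum of the labels on the path from
the root. The times $t_\lambda$ of the leaves $\lambda$ are identically
distributed, and they lie in $[t,t+2C_1^n]$.

Let $W_n(t)$ be the array that records, for every edge, the displacement
of the walk between the times at its two ends. It determines all the
vectors $z_{t_\lambda}-z_t$. It takes values in a set, independent of
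$t$, of cardinality at most
\begin{equation}\label{eq:shapes}
\prod_{i=1}^n(3DC_1^i)^{d\,2^{n-i+1}}=e^{O(2^n)}.
\end{equation}

\begin{lemma}[Few coincidences among the leaves]\label{lem:tree}
Let $p$ be a large prime with $C_1^n\le p^{1/3}$, let $u\in\F_p^d$, and
let $\lambda$ be a leaf. Given $t$ and $t_\lambda$, the expected number
of leaves $\lambda'$ with
$F(z_{t_{\lambda'}}+u)\equiv F(z_{t_\lambda}+u)\pmod p$ is $O(1)$.
\end{lemma}

\begin{proof}
There are $2^{i-1}$ leaves $\lambda'$ whose last common ancestor with
$\lambda$ has height $i$. For such a leaf, fix every label except the
first one on the path from that ancestor to $\lambda'$. Then $t_\lambda$
is fixed, and $t_{\lambda'}$ is uniform on $C_1^i$ consecutive times. By
Lemma~\ref{lem:quadric}, the congruence has probability $O(4^{-i})$. Now
sum over $i$.
\end{proof}

\subsection{Sieving along lines}

\begin{proposition}[Walks on almost primes are wide]\label{prop:width}
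Let $R$ be large and $(\log_2R)^2\le\log T\le\log R$. The box of a
$D$-walk $\{z_0,\ldots,z_T\}\subset\cA(R)$ satisfies
\[
s\ge2\qquad\text{and}\qquad\log N_2\gg\frac{\log T}{\log_2R}.
\]
\end{proposition}

\begin{proof}
Put $N_2:=0$ if $s=1$. Let $v:=v_1$ and $w:=(\log R)^{100}$, and let $U$
be a large constant. Let $L=2^n$ be the largest power of two with
$w^{4UL}\le T$. Then $L\asymp\log T/(U\log_2R)$ and $2C_1^n\le T/2$.

Fix $t\le T/2$. By Lemma~\ref{lem:tree} with $u=0$ and a very large
prime, some outcome of the tree rooted at $t$ has only $O(L)$ pairs of
leaves with equal values of $F$. By the Cauchy--Schwarz inequality, $F$
takes $\gg L$ distinct values on its leaves. Choose one such outcome for
each $t$.

The walk lies on at most $(2N_2+1)^d$ lines of the form $z+\Z v$. By
\eqref{eq:shapes} and the pigeonhole principle, there is a set
$\mathcal T$ of times with
\begin{equation}\label{eq:manytimes}
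|\mathcal T|\ge Te^{-O(L)}(2N_2+1)^{-d}
\end{equation}
for which the points $z_t$ lie on a single such line and the arrays
$W_n(t)$ coincide. Let $z$ be one of these points. Choose a set
$\mathcal Y$ of $\gg L$ leaf displacements with the values $F(z+y)$
$(y\in\mathcal Y)$ distinct, and put
\[
f_y(m):=F(z+y+mv)\qquad(y\in\mathcal Y).
\]
Each $t\in\mathcal T$ gives a different integer $m\ll T$ such that
$\omega(f_y(m))\le K$ for all $y\in\mathcal Y$.

The $f_y$ are distinct and have the same leading coefficient $F(v)$.
Each is either irreducible over $\Q$ or has a double root. They are
therefore pairwise coprime, and their resultants are nonzero integers of
size $R^{O(1)}$. Let $\mathcal P$ be the set of primes in $(w,w^U]$ that
divide neither $F(v)$ nor any of these resultants. This omits only
$O(\log^3R)$ primes. For $p\in\mathcal P$, the polynomial $f:=\prod f_y$
has
\[
\varrho(p)=\sum_{y\in\mathcal Y}
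\Big(1+\Big(\frac{\Delta(z+y,v)}p\Big)\Big)
\]
roots modulo $p$. Each discriminant here is zero or a nonsquare of size
$R^{O(1)}$. Mertens' theorem, Lemma~\ref{lem:char} and partial summation
give
\[
\mu:=\sum_{p\in\mathcal P}\frac{\varrho(p)}p
=|\mathcal Y|(\log U+o(1))\gg L\log U.
\]
In particular $\mu\ge2KL$ if $U$ is large.

Let $X(m)$ count the primes $p\in\mathcal P$ dividing $f(m)$. On a
complete period, $X$ is a sum of independent Bernoulli variables, and it
has mean $\mu$. Hence $\E e^{\pm a(X-\mu)}\le e^{a^2\mu}$ for
$0\le a\le1$. Taking $a=\sqrt{L/\mu}$ gives
$\E(X-\mu)^{2L}\le(4eL\mu)^L$. On expanding $(X-\mu)^{2L}$ in centered
indicators, we get at most $w^{2UL}$ terms, each bounded by $1$ and of
period at most $w^{2UL}$. Consequently
\[
\sum_{m\ll T}(X(m)-\mu)^{2L}\ll T(4eL\mu)^L+w^{4UL}\ll T(4eL\mu)^L.
\]
The integers $m$ arising from $\mathcal T$ have $X(m)\le KL\le\mu/2$, so
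$|\mathcal T|\ll T(16eL/\mu)^L$. If the constant $U$ is large enough,
comparison with \eqref{eq:manytimes} gives $(2N_2+1)^d\ge e^L$.
\end{proof}

\section{Almost invariant distributions}\label{sec:additive}

Let $V$ be a subspace of $\F_p^d$. Let $Z,A_1,\ldots,A_{2k}$ be random
elements of $\F_p^d$, and suppose that each $A_l$ takes values in a
fixed coset of $V$. No independence is assumed. Put
$A:=(A_1,\ldots,A_{2k})$ and $x:=\sum_l(-1)^lA_l$, and define
\begin{equation}\label{eq:three}
\alpha:=I(Z;A),\qquad g:=\frac1{2k}\sum_lI(Z+A_l;A),\qquad
\psi:=\log|V|-H(x).
\end{equation}
These numbers are nonnegative, and
\begin{equation}\label{eq:growth}
\frac1{2k}\sum_lH(Z+A_l)=H(Z)+g-\alpha.
\end{equation}

\begin{lemma}[Growth or invariance]\label{lem:basis}
Let $\nu$ be the law of $Z$, and let $\zeta:=\alpha+g+\psi$. There is a
constant $0<c_2<1$ such that
\[
\textup{(i)}\ \ \|\nu-\nu*\uu_V\|\ll\zeta^{1/2},\qquad\quad
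\textup{(ii)}\ \ \delta(Z,V)\ll(1+\zeta)^{c_2}(\log p)^{1-c_2}.
\]
\end{lemma}

For the proof we need a bound for sums of dependent variables. Its first
step is the usual proof of the entropy form of the
Balog--Szemer\'edi--Gowers lemma \cite{TaoEntropy,GGMT}.

\begin{lemma}\label{lem:dependent}
Let $Y,Y'$ be random elements of $\F_p^d$ with $H(Y,Y'\mid A)\ge2h$.
Suppose that each of $Y$, $Y'$, $Y-Y'$ and $Y-A_l$ $(1\le l\le2k)$ has
entropy at most $h+\vartheta$. Then $H(x)\le h+O(\vartheta)$.
\end{lemma}

\begin{proof}
Put $E:=Y-Y'$, and write $H_E$ for entropy conditioned on $E$. Given
$E$, let $Y_1,Y_2$ have the law $(Y|E)$ and be independent of each other
and of $(A,Y,Y')$. We have
\[
H_E(Y)\ge H_E(Y\mid A)\ge H(Y,Y'\mid A)-H(E)\ge h-\vartheta.
\]
The variable $Y-Y_1$ is a function of $(Y,Y_1)$ and also of
$(Y',Y_1-E)$, and $Y_1-E$ has the law of $Y'$. The joint entropy of
these two pairs is $H(Y,Y')+H_E(Y)\ge3h-\vartheta$. By
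Lemma~\ref{lem:entropy}(c),
\[
H_E(Y_1-Y_2)=H_E(Y-Y_1)\le H(Y-Y_1)\le h+5\vartheta.
\]
Parts (a) and (b) of that lemma now give, in turn,
\begin{align*}
H_E(A_l-Y_1)&\le H_E(A_l-Y)+H_E(Y-Y_1)-H_E(Y\mid A_l)\le h+7\vartheta,\\
H_E(A_l-Y_1+Y_2)&\le H_E(A_l-Y_1)+H_E(Y_2-Y_1)-H_E(Y_1)\le h+13\vartheta.
\end{align*}
By symmetry, the last bound holds for $\pm A_l+Y_1-Y_2$. If $S$ is any
$\F_p^d$-valued function of $A$, part (a) yields
\begin{align*}
H_E(S\pm A_l+Y_1)&\le H_E(S+Y_2)+H_E(\pm A_l+Y_1-Y_2)-H_E(Y_2)\\
&\le H_E(S+Y_1)+14\vartheta.
\end{align*}
Starting from $S=0$, we obtain $H_E(x)\le H_E(x+Y_1)\le h+O(\vartheta)$.
Finally, $H(x)-H_E(x)\le I(A;Y,Y')\le2\vartheta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
After a translation we may assume that every $A_l$ lies in $V$.

(i) Write $\nu+a$ for the translate of $\nu$ by $a$, and let $\nu_l$ be
the law of $Z+A_l$. By Pinsker's inequality, $(Z|A)$ is within
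$O(\zeta^{1/2})$ of $\nu$ on average, and its translate by $A_l$ is
within $O(\zeta^{1/2})$ of $\nu_l$. Hence
$\E\|(\nu+A_l)-\nu_l\|\ll\zeta^{1/2}$. The function
$\phi(a):=\|(\nu+a)-\nu\|$ is even and subadditive. If $(A',x')$ is an
independent copy of $(A,x)$, then $\E\phi(A_l-A'_l)\ll\zeta^{1/2}$ for
each $l$, and so $\E\phi(x-x')\ll\zeta^{1/2}$. The law of $x-x'$ is
within $\sqrt{2\psi}$ of $\uu_V$. Thus the mean of $\phi$ on $V$ is
$O(\zeta^{1/2})$, which proves (i).

(ii) Put $\zeta':=1+\alpha+g$. It suffices to show, when $Z$ takes
values in $V$, that
\begin{equation}\label{eq:inV}
H(x)\le H(Z)+O\big((\zeta')^{c_2}(\log p)^{1-c_2}\big).
\end{equation}
Indeed, $Z\bmod V$ is a function of $Z$ and of each $Z+A_l$.
Conditioning on it therefore does not increase $\alpha$ or $g$ on
average, and it lowers $H(x)$ by at most $\alpha$. By \eqref{eq:inV} and
Jensen's inequality,
$\delta(Z,V)\le\psi+\alpha+O((1+\zeta)^{c_2}(\log p)^{1-c_2})$. This
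implies (ii), since $\zeta\ll\log p$.

Let $Z\in V$, put $A_0:=0$, and let $\iota,\iota'$ be uniform in
$\{0,\ldots,2k\}$, independent of each other and of $(Z,A)$. The pair
$U_0:=Z+A_\iota$, $U_1:=Z+A_{\iota'}$ is exchangeable. Extend it to a
stationary reversible Markov chain $(U_n)_{n\in\Z}$, using fresh
randomness to go forward from $U_1$ and backward from $U_0$. The
function $G(n):=H(U_n\mid U_0)$ is nondecreasing for $n\ge0$. We have
$I(U_0;A,\iota)\ll\zeta'$, and hence
\begin{equation}\label{eq:Gupper}
G(n)\le H(U_0)\le H(Z)+O(\zeta'),\qquad I(U_0;U_1-U_0)\ll\zeta'.
\end{equation}
The first $n$ increments of the chain have joint entropy at most
$nH(U_1-U_0)$. Given $U_0$, their entropy is exactly
$nH(U_1-U_0\mid U_0)$. Their mutual information with $U_0$ is therefore
$O(n\zeta')$, and so
\begin{equation}\label{eq:increments}
H(U_n-U_0)\le G(n)+O(n\zeta').
\end{equation}

Take $Y:=U_{n+1}-Z$ and $Y':=U_{-n}-Z$, which have the same law.
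Conditioning on $(Z,A,\iota,\iota')$ shows that
\[
H(Y,Y'\mid A)\ge2G(n),\qquad H(Y-A_l)\ge G(n)\quad(0\le l\le2k).
\]
As $\iota$ is independent of $(Y,A)$, the average of $H(Y-A_l)$ over $l$
is at most $H(Y-A_\iota)=H(U_{n+1}-U_0)$. Also $Y-Y'=U_{n+1}-U_{-n}$. By
\eqref{eq:increments}, Lemma~\ref{lem:dependent} applies with $h=G(n)$
and $\vartheta\ll G(2n+1)-G(n)+(n+1)\zeta'$. Thus, for a constant
$C\ge2$,
\[
H(x)-G(n)\le C\big(G(2n+1)-G(n)\big)+C(n+1)\zeta'.
\]
For $b_j:=H(x)-G(2^j-1)$ this reads $b_{j+1}\le(1-1/C)b_j+2^j\zeta'$.
It follows that
\[
b_j\le(1-1/C)^jd\log p+2^j\zeta'.
\]
We may assume $\zeta'\le\log p$, as \eqref{eq:inV} is otherwise trivial.
Choosing $2^j\asymp((\log p)/\zeta')^{1/2}$ and using \eqref{eq:Gupper},
we obtain \eqref{eq:inV}.
\end{proof}

\section{Random jumps along a walk}\label{sec:jumps}

Throughout this section we fix a $D$-walk that is long enough to contain
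all the times considered.

A \emph{jump of size $\tau\ge1$} from time $t$ is made as follows. Let
$B$ be the box of $\{z_t,\ldots,z_{t+T}\}$, where
$T:=\lceil e^\tau\rceil$. Choose $x\in B$ uniformly. By
Lemma~\ref{lem:box},
\[
x=\sum_{l=1}^{2k}(-1)^la_l,\qquad
z_t+a_l\in\{z_t,\ldots,z_{t+T}\}.
\]
Choose $\iota\in\{1,\ldots,2k\}$ uniformly and independently, and move
to the time at which the walk visits $z_t+a_\iota$. The \emph{record}
$\xi:=(B,a_1,\ldots,a_{2k},\iota)$ of the jump has $e^{O(\tau)}$
possible values.

A \emph{run with parameters $(\tau_1,\Lambda,r)$} consists of $r$
successive jumps of sizes $\tau_1,\ldots,\tau_r$, where
\[
\tau_{i+1}:=\tau_i\Lambda^{-d-3}\qquad(1\le i\le r).
\]
It visits times $t_0\le t_1\le\cdots\le t_r$. The starting time may be
random, and by \emph{the past} we mean $t_0$ together with all the
choices that led to it.

We prove two results about runs. The first concerns a bounded number of
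long jumps. Call a subset of $\F_p^d$ \emph{$\kappa$-sparse} if it has
at most $p^{1-\kappa}$ points on every line $u+\F_pv$ with $F(v)\ne0$ in
$\F_p$.

\begin{proposition}[Sparse lists require information]\label{prop:top}
For each $0<\kappa<1$ there are constants $r_0,\Lambda_0\ge2$ and
$0<\eta<1$, depending also on $\kappa$, such that the following holds
for large $P$. Make a run with parameters $(P/\Lambda_0,\Lambda_0,r_0)$,
and let $t^*$ be a random time at most $e^{\eta P}$ steps after its end.
Let $W$ be a random variable with
\[
I(z_{t^*}\bmod Q_P;W)\le\eta P.
\]
For each $p\in\cB_P$, let $\cL_p$ be a $\kappa$-sparse set determined by
$W$. Then, for an independent uniform $p\in\cB_P$,
\[
\PR(z_{t^*}\bmod p\in\cL_p)\le\tfrac1{100}.
\]
\end{proposition}

The second result concerns many shorter jumps. Put
\begin{equation}\label{eq:gamma}
\gamma:=\frac{\log2}{3\log C_1}<\frac1{100},\qquad
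\beta:=\frac\gamma{16d}.
\end{equation}
A \emph{descent at $Y$} consists of $4d$ successive runs, of which the
$b$-th has parameters
\begin{equation}\label{eq:descent}
\tau_1=Y^{\gamma/2-(b-1)\beta},\qquad\Lambda=(\log Y)^5,\qquad
r=\big\lceil(\log Y)^{2/(2+c_2)}\big\rceil.
\end{equation}
In each of these runs $\tau_{r+1}=\tau_1Y^{-o(1)}$. A plane in $\F_p^d$
with basis $v,v'$ is \emph{split} if $\Delta(v,v')$ is a nonzero square
modulo $p$.

\begin{proposition}[Covering split planes]\label{prop:bottom}
Let $R$ be large, and suppose that the walk lies in $\cA(R)$. Let
$\exp\sqrt{\log_2R}\le Y\le\log R$ and $Y\le P\le Y^2$. From a fixed
time make a descent at $Y$, followed by any random forward move of at
most $\exp(Y^{\gamma/4})$ steps. For $p\in\cB_P$, let $\sigma_p$ be the
law of the total displacement modulo $p$. Then
$\sigma_p\ge\rho_p-\rho'_p$, where $\rho_p$ is a nonnegative combination
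of uniform measures on translates of split planes, $\rho'_p\ge0$, and
\[
\|\rho_p\|\le1,\qquad\E_p\|\rho_p\|\ge\tfrac18,\qquad
\E_p\|\rho'_p\|\ll Y^{-\beta/4}.
\]
\end{proposition}

\subsection{The effect of one run}
Consider a run with records $\xi_1,\ldots,\xi_r$, together with a random
variable $W$. Suppose that $P$ and $r$ exceed suitable constants, and
that
\begin{equation}\label{eq:runhyp}
\begin{gathered}
r\le\log P,\qquad\Lambda\ge r^2,\qquad
\log P\le\tau_{r+1}\le\tau_1\le P,\\
I(\xi_1,\ldots,\xi_r;W\mid\text{past})\le\tau_{r+1}.
\end{gathered}
\end{equation}
Let $p$ be an independent uniform element of $\cB_P$, and put
$S_i:=z_{t_i}\bmod p$.

Let $B_i$ be the box of the $i$-th jump, with data $v_j,N_j$. Among the
$d+1$ numbers $\tau_i\Lambda^{-2},\ldots,\tau_i\Lambda^{-d-2}$, let
$h_i$ be the first for which no $\log N_j$ lies in $(h_i,\Lambda h_i]$.
Call the coordinate $j$ \emph{short} if $\log N_j\le h_i$, and
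\emph{long} otherwise. Let $V_i\subset\F_p^d$ be the span of the $v_j$
with $j$ long. Then
\begin{equation}\label{eq:long}
\log N_j>\tau_i\Lambda^{-2}\quad\Longrightarrow\quad v_j\bmod p\in V_i.
\end{equation}
Let $J_i$ be an $M_i$-selection from $\cB_P$, where
$M_i:=\lceil h_i/\log P\rceil$. We draw these selections in advance, one
for each $i$ and each possible value of $M_i$, independently of
everything else.

We reveal part of each record. Let $\cF_0$ be the $\sigma$-algebra
generated by the past, $p$ and the selections. Obtain $\cF_i^-$ from
$\cF_{i-1}$ by revealing $B_i$ and, for each vector $a_l$ of the $i$-th
jump, its short coordinates and its residues modulo the primes in $J_i$.
Obtain $\cF_i$ from $\cF_i^-$ by revealing the index $\iota$ of that
jump. Finally, let $\cH_i$ be generated by $\cF_{i-1}$,
$\xi_i,\ldots,\xi_r$ and $W$, and put
\[
\nu_i:=(S_r|\cH_i).
\]

\begin{lemma}[A run produces invariance]\label{lem:run}
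Under the hypotheses \eqref{eq:runhyp} we have
\begin{equation}\label{eq:run1}
\frac1r\sum_{i=1}^r\E\,\delta(\nu_i,V_i)\ll r^{-c_2}\log P.
\end{equation}
If in addition $r\asymp(\log P)^{2/(2+c_2)}$ and $\Lambda\ge(\log P)^4$,
then, uniformly as $P\to\infty$,
\begin{equation}\label{eq:run2}
\frac1r\sum_{i=1}^r\E\|\nu_i-\nu_i*\uu_{V_i}\|=o(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\theta:=(\log P)/\Lambda$. Let $A^{(i)}$ be the tuple
$(a_l\bmod p)_l$ of the $i$-th jump. On each atom of $\cF_i^-$, every
entry of this tuple lies in a fixed coset of $V_i$. We may thus define
$\alpha_i,g_i,\psi_i$ on that atom by \eqref{eq:three}, with
$Z=S_{i-1}$, $A=A^{(i)}$ and $V=V_i$. Put
\[
\zeta_i:=\alpha_i+g_i+\psi_i,\qquad
\delta_i:=\delta((S_{i-1}|\cF_i^-),V_i).
\]

\emph{Step 1: approximate independence.} Let
$W_i:=(\xi_{i+1},\ldots,\xi_r,W)$. The records in $W_i$ have total
entropy $O(\tau_{i+1})$. By \eqref{eq:runhyp} and the chain rule, the
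mutual information of $\xi_i$ and $W_i$, given the past and any function
of $\xi_1,\ldots,\xi_i$, is $O(\tau_{i+1})$. Condition on everything
revealed up to stage $i$, apart from $p$, the selections for the $i$-th
jump, and the residues modulo $J_i$. Then apply Lemma~\ref{lem:pin}.
Since $M_i\ge\Lambda\tau_{i+1}/\log P$, we obtain
\[
I(A^{(i)};W_i\mid\cF_i)\ll\theta.
\]
Given $\cF_i$, the point $S_i$ is a function of
$A^{(1)},\ldots,A^{(i)}$. Everything revealed about the jumps after the
$j$-th is a function of $W_j$ and $\cF_0$. Hence
\[
I(S_i;W_i\mid\cF_i)
\le\sum_{j\le i}I(A^{(j)};W_i\mid\cF_i,A^{(j+1)},\ldots,A^{(i)})
\le\sum_{j\le i}I(A^{(j)};W_j\mid\cF_j)\ll r\theta.
\]
Using this with $i-1$ in place of $i$, and the chain rule again, we get
\begin{equation}\label{eq:indep}
I(S_{i-1};\cF_i^-\mid\cF_{i-1})+I(S_{i-1};\cH_i\mid\cF_i^-)\ll r\theta.
\end{equation}
In particular, $\E\alpha_i\ll r\theta$.

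\emph{Step 2: the long coordinates remain uniform.} Fix the past, the
selections, the data revealed about the earlier jumps, and $B_i$. The
long coordinates of $x$, say $s'$ in number, are independent and uniform
on intervals of more than $e^{\Lambda h_i}$ integers. Let
$M':=\lfloor\Lambda h_i/\log2P\rfloor$, so that $1\le M'\le|\cB_P|$. If
$Q$ is a product of $M'$ distinct primes of $\cB_P$, then
$Q\le e^{\Lambda h_i}$. The long coordinates modulo $Q$ therefore have
entropy $s'\log Q-O(1)$.

The remaining data in $\cF_i^-$, apart from $p$, take $e^{O(h_i)}$
values. By subadditivity, the entropies of the long coordinates modulo
$q$, given these data, fall short of $s'\log q$ by a total of $O(h_i)$
as $q$ runs over the prime factors of $Q$. We average over $Q$, and note
that $h_i/M'\ll\theta$. This gives
\begin{equation}\label{eq:psi}
\E\psi_i\ll\theta.
\end{equation}

\emph{Step 3: proof of \eqref{eq:run1}.} Given $\cF_i^-$, the index
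$\iota$ is uniform and independent of $(S_{i-1},A^{(i)})$. By
\eqref{eq:growth} and \eqref{eq:indep},
\[
\E g_i=H(S_i\mid\cF_i)-H(S_{i-1}\mid\cF_{i-1})+O(r\theta).
\]
These differences telescope, and $r^2\theta\le\log P$. Thus
$\sum_i\E(1+\zeta_i)\ll\log P$. Lemma~\ref{lem:basis}(ii) and Jensen's
inequality give
\begin{equation}\label{eq:deltai}
\frac1r\sum_i\E\delta_i\ll r^{-c_2}\log P.
\end{equation}
The measure $\nu_i$ is a translate of $(S_{i-1}|\cH_i)$. So
\eqref{eq:run1} follows from \eqref{eq:deltai}, \eqref{eq:cond} and
\eqref{eq:indep}.

\emph{Step 4: proof of \eqref{eq:run2}.} Now $r^2\theta=o(1)$ and
$\log P\asymp r^{1+c_2/2}$. Call $i$ \emph{good} if
$\delta_i\le r^{1-c_2/4}$. This event lies in $\cF_i^-$. By
\eqref{eq:deltai} and Markov's inequality, a uniformly chosen $i$ is
good with probability $1-O(r^{-c_2/4})$.

Let $U_i$ be the sum of the spaces $V_j$ over all good $j\le i$, and put
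\[
\Phi_i:=\E\,\delta((S_i|\cF_i),U_i),\qquad\Phi_0=0.
\]
By \eqref{eq:cond}, \eqref{eq:indep} and \eqref{eq:subadd},
\[
\E\,\delta((S_{i-1}|\cF_i^-),U_i)
\le\Phi_{i-1}+O(r\theta)+r^{1-c_2/4}\,\PR(U_i\ne U_{i-1}).
\]
On an atom of $\cF_i^-$, adding $a_l$ to $S_{i-1}$ raises its deficiency
along $U_i$ by at most $\alpha_i$. This follows from \eqref{eq:cond} on
conditioning on $A^{(i)}$. If $i$ is good, then $V_i\subset U_i$, and so
adding $a_l$ does not change the entropy modulo $U_i$. In that case
\eqref{eq:growth} shows that the deficiency falls by exactly
$g_i-\alpha_i$, on average over $l$. Therefore
\[
\Phi_i\le\Phi_{i-1}+O(r\theta)+r^{1-c_2/4}\,\PR(U_i\ne U_{i-1})
-\E\big(g_i\mathbf 1_{i\text{ good}}\big).
\]
The space $U_i$ changes at most $d$ times, and $\Phi_r\ge0$. Summing
over $i$, we find that
\[
\frac1r\sum_i\E\big(g_i\mathbf 1_{i\text{ good}}\big)
\ll r^{-c_2/4}+r\theta=o(1).
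\]
Together with \eqref{eq:indep} and \eqref{eq:psi}, this shows that
$\min(1,\zeta_i)$ has mean $o(1)$ for a uniformly chosen $i$.
Lemma~\ref{lem:basis}(i) now gives \eqref{eq:run2} with
$(S_{i-1}|\cF_i^-)$ in place of $\nu_i$. By \eqref{eq:indep} and
Pinsker's inequality, that measure is within $o(1)$ of $(S_{i-1}|\cH_i)$
on average, and the proof is complete.
\end{proof}

\subsection{Long jumps}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
Let $r=r_0$ be large, let $\Lambda_0:=r^2$, and define $\eta$ by
$(d+2)\eta P=\tau_{r+1}$. Thus $\eta$ does not depend on $P$. The
assertion involves only the joint law of $z_{t^*}\bmod Q_P$ and $W$. We
may therefore suppose that, given $z_{t^*}\bmod Q_P$, the variable $W$
is independent of the past, the run and $t^*$. Put
$W':=(z_{t^*}-z_{t_r},W)$. Then
\[
I(\xi_1,\ldots,\xi_r;W'\mid\text{past})
\le H(z_{t^*}-z_{t_r})+\eta P\le\tau_{r+1},
\]
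so Lemma~\ref{lem:run} applies with $W'$.

Fix $i$ and an atom of $\cH_i$. On this atom the set $\cL_p$ is fixed,
and the law of $Z:=z_{t^*}\bmod p$ is a translate of $\nu_i$. Let $v_1$
be the first generator of $B_i$. Since $N_1\gg e^{\tau_i/d}$,
\eqref{eq:long} shows that $\ell:=\F_pv_1\subset V_i$. Suppose that
$p\nmid F(v_1)$, and let $\pi$ be the conditional probability that
$Z\in\cL_p$. By sparseness,
\[
H(Z\mid Z\bmod\ell)\le\log2+(1-\kappa\pi)\log p,
\]
and hence $\kappa\pi\log p\le\delta(\nu_i,V_i)+\log2$.

The nonzero integer $F(v_1)$ is independent of $p$ and has size
$e^{O(P/\Lambda_0)}$. So $p\mid F(v_1)$ with probability
$O(1/\Lambda_0)$. Averaging over the atoms and over $i$, and using
\eqref{eq:run1}, we obtain
\[
\PR(Z\in\cL_p)\ll\frac{r^{-c_2}}\kappa+\frac1{\kappa\log P}+\frac1{r^2}.
\]
The result follows if $r$ and then $P$ are large enough.
\end{proof}

\subsection{Short jumps}

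\begin{proof}[Proof of Proposition~\ref{prop:bottom}]
Let $X_1,\ldots,X_{4d}$ be the displacements in the runs, and let
$X_\infty$ be that of the final move. Write
$X_{>b}:=(X_{b+1},\ldots,X_{4d},X_\infty)$ and $a:=\gamma/2-(b-1)\beta$.
Then $H(X_{>b})\ll Y^{a-\beta}$. For each $b$ take an independent
$\lceil Y^{a-\beta/2}\rceil$-selection from $\cB_P$, and let $E_b$ list
the residues of $X_b$ modulo its primes. Let $p\in\cB_P$ be uniform and
independent. Let $\cE$ be generated by $p$, these selections,
$E_1,\ldots,E_{4d}$ and $X_\infty$.

By the chain rule and Lemma~\ref{lem:pin},
\[
I(X_b\bmod p;X_{>b}\mid\cE)
\le\E\,I(X_b\bmod p;X_{>b}\mid E_1,\ldots,E_b)\ll Y^{-\beta/2},
\]
where the expectation is over $p$ and the selections. Given $\cE$,
compare the joint law of the variables $X_b\bmod p$ with the product of
their marginals. The mean relative entropy is at most the sum over $b$
of the above quantities. Define
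\[
\widetilde\sigma_p:=\E\big[(X_1\bmod p|\cE)*\cdots*(X_{4d}\bmod p|\cE)
*(X_\infty\bmod p|\cE)\ \big|\ p\big]
\]
and $\rho'_p:=|\sigma_p-\widetilde\sigma_p|$. Pinsker's inequality gives
$\E_p\|\rho'_p\|\ll Y^{-\beta/4}$. It remains to find a suitable
$\rho_p\le\widetilde\sigma_p$.

With the above selections fixed, apply Lemma~\ref{lem:run} to the $b$-th
run and $W=(E_b,X_{>b})$. This is allowed, because
$H(W)\ll Y^{a-\beta/2}\log Y$ and $\tau_{r+1}=Y^{a-o(1)}$. Choose the
index $i$ uniformly. Let $\nu^{(b)}:=(X_b\bmod p|\cH_i)$, which is a
translate of $\nu_i$. Let $\Pi_b$ be the span modulo $p$ of the first
two generators $v_1,v_2$ of $B_i$. By Proposition~\ref{prop:width} these
exist, and
\[
\log N_1\ge\log N_2\gg\tau_i/\log_2R.
\]
As $\Lambda^2\ge(\log_2R)^5$, \eqref{eq:long} gives $\Pi_b\subset V_i$.
Thus, by \eqref{eq:run2}, with probability $1-o(1)$ the measure
$\nu^{(b)}$ is within $1/(800d)$ of a $\Pi_b$-invariant probability
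measure. The nonsquare integer $\Delta(v_1,v_2)$ is independent of $p$
and has size $\exp\{O(P^{1/200})\}$. By Lemma~\ref{lem:char}, $\Pi_b$ is
split with probability $\frac12+o(1)$.

Since $\cH_i$ contains $\cE$, we have
$\E[\nu^{(b)}\mid\cE]=(X_b\bmod p|\cE)$. Now sample the pairs
$(\nu^{(b)},\Pi_b)$, $1\le b\le4d$, \emph{independently} from their
conditional laws given $\cE$. Then $\widetilde\sigma_p$ is the average
of the translate of $\nu^{(1)}*\cdots*\nu^{(4d)}$ by $X_\infty$. The
expected number of split planes is $2d+o(1)$, so more than $d$ of them
are split with probability at least $\frac13-o(1)$. At most $d$ indices
$b$ have $\Pi_b\not\subset\Pi_1+\cdots+\Pi_{b-1}$. Hence, with
probability at least $\frac14$, all $4d$ measures have the approximate
invariance above, and some split plane $\Pi=\Pi_b$ lies in
$\Pi_1+\cdots+\Pi_{b-1}$.

In this event put $\mu:=\nu^{(1)}*\cdots*\nu^{(b-1)}$ and
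$\mu':=\nu^{(b)}*\cdots*\nu^{(4d)}$. Each is within $1/200$ of a
$\Pi$-invariant measure, and so within $1/100$ of its own convolution
with $\uu_\Pi$. For each of them, therefore, mass at least $9/10$ lies
on cosets of $\Pi$ on which the conditional law is within $1/10$ of
uniform.

Take one such conditional law for $\mu$ and one for $\mu'$, and truncate
both at height $p^{-2}$. We obtain functions $f,f'$, each of mass at
least $19/20$. For $y,y'$ in the two cosets,
\[
f(y)f'(y')\ge p^{-2}\big(f(y)+f'(y')-p^{-2}\big).
\]
Thus $f*f'\ge\frac9{10}p^{-2}$ at every point of the sum of the cosets.
It follows that $\mu*\mu'$ dominates a $\Pi$-invariant measure of mass
at least $(9/10)^3>\frac12$. Translate this measure by $X_\infty$, take
the zero measure outside our event, and average with $p$ fixed. The
result is the required $\rho_p$.
\end{proof}

\section{The information carried by a walk}\label{sec:final}

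Suppose that $R$ is large and that $\cA(R)$ contains a $D$-walk with at
least $\exp\{(\log R)^\eps\}$ terms. With $\beta$ as in
\eqref{eq:gamma}, let $\kappa:=\beta/20$. Take $r_0,\Lambda_0,\eta$ from
Proposition~\ref{prop:top}, and put $C_2:=10d/\eta$. Let $j_0$ be a
large fixed integer; implied constants below do not depend on it. Define
\[
Y_1:=(\log R)^{\eps/2},\qquad Y_{j+1}:=Y_j^{\gamma/8}\quad(1\le j<j_0).
\]
The $j$-th \emph{window} is the set of numbers $P=Y_jC_2^a\le Y_j^2$
with $a=0,1,2,\ldots$. The corresponding sets $\cB_P$ are all disjoint.
Let $Q_P^-$ be the product of $Q_{P'}$ over all $P'<P$ in all the
windows. By the prime number theorem,
\begin{equation}\label{eq:Qminus}
d\log Q_P^-\le3dP/C_2\le\eta P/2.
\end{equation}

We construct a random time $t$. Start from time $0$, and do the
following for $j=1,\ldots,j_0$ in turn.
\begin{itemize}
\item For each $P$ in the $j$-th window, in decreasing order, make a run
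with parameters $(P/\Lambda_0,\Lambda_0,r_0)$. Call the time reached
after all these runs $t_j^*$.
\item Make a descent at $Y_j$.
\end{itemize}
Finally, add an independent uniform integer from $[1,Y_1^{10}]$, and
call the result $t$.

Let $n_j$ be the largest integer with $C_1^{n_j}\le Y_j^{1/3}$, so that
$2^{n_j}\asymp Y_j^\gamma$. We shall attach to $t$ trees of height at
most $n_1$. For large $R$, the sizes of the jumps show that all times
used are less than $\exp(Y_1^2)-1$, so they belong to the walk. They
also show that $t_j^*$ is at most $e^{\eta P}$ steps after the end of
the run for any $P$ in the $j$-th window. Likewise, every leaf is at
most $\exp(Y_j^{\gamma/4})$ steps after the end of the descent at $Y_j$.
Because of the final uniform shift, we have the following property.
\begin{equation}\label{eq:shift}
\begin{gathered}
\text{If $t'-t\in[0,2C_1^{n_1}]$ is independent of $t$, then $t$ and $t'$}\\
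\text{can be coupled so as to differ with probability at most $Y_1^{-9}$.}
\end{gathered}
\end{equation}
Define the entropy per leaf
\[
\Psi(n,Q):=2^{-n}H\big(W_n(t)\mid z_t\bmod Q\big).
\]
By \eqref{eq:shapes}, $0\le\Psi(n,Q)\ll1$.

\begin{proposition}[The cost of avoiding the primes in $\cB_P$]
\label{prop:cost}
There is a constant $c_3>0$ such that, for every $P$ in the $j$-th
window,
\[
\Psi(n_j,Q_P^-)-\Psi(n_j,Q_P^-Q_P)
+\sum_{p\in\cB_P}\PR\big(p\mid F(z_t)\big)\ge\frac{c_3}{\log P}.
\]
\end{proposition}

We deduce the theorem first.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1\le n<n_1$. The array $W_{n+1}(t)$ consists of two displacements,
of entropy $O(n)$, and the arrays of the two subtrees. If $t'$ is the
time at the root of one subtree, it follows that
\[
H\big(W_{n+1}(t)\mid z_t\bmod Q\big)
\le2H\big(W_n(t')\mid z_{t'}\bmod Q\big)+O(n).
\]
Couple $t'$ with $t$ as in \eqref{eq:shift}, and condition on whether
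they agree. By \eqref{eq:shapes}, replacing $t'$ by $t$ on the right
costs $O(1+2^nY_1^{-9})=O(1)$. Hence, uniformly in $Q$,
\begin{equation}\label{eq:monotone}
\Psi(n+1,Q)\le\Psi(n,Q)+O(n2^{-n}).
\end{equation}

Sum the inequality of Proposition~\ref{prop:cost} over all $P$, in
increasing order. Within a window the terms involving $\Psi$ telescope.
On passing to the next larger window, $n$ increases while $Q$ stays the
same, so \eqref{eq:monotone} applies. These terms therefore contribute
at most
\[
\Psi(n_{j_0},1)+O\Big(\sum_nn2^{-n}\Big)\ll1.
\]
The probabilities contribute at most $\E\,\omega(F(z_t))\le K$. On the
other hand, $\sum1/\log P\ge1/(2\log C_2)$ in each window. We conclude
that $j_0\ll1$, which is false if $j_0$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
Write $Y,n,t^*$ for $Y_j,n_j,t_j^*$, and put
\[
L:=2^n,\qquad X:=z_t-z_{t^*},\qquad
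Z:=z_{t^*}\bmod Q_P^-Q_P,\qquad Z^-:=z_{t^*}\bmod Q_P^-.
\]
The difference of the two values of $\Psi$ is nonnegative. We may
therefore assume that
\begin{equation}\label{eq:fewzeros}
\sum_{p\in\cB_P}\PR\big(p\mid F(z_t)\big)\le\frac{c_3}{\log P}.
\end{equation}
The pair $(X,W_n(t))$, which we call a \emph{sample}, determines the
vectors $y_\lambda:=z_{t_\lambda}-z_{t^*}$. Let $\Omega_p$ be the set of
zeros of $F$ in $\F_p^d$. We say that the sample \emph{hits}
$u\in\F_p^d$ if $u+y_\lambda\in\Omega_p$ for some leaf $\lambda$.

\emph{Step 1: most residues are often hit.} Given $Z$, let $\sigma_p$ be
the law of $y_\lambda\bmod p$, which is the same for all leaves. Apply
Proposition~\ref{prop:bottom} for each value of $t^*$, and average over
$(t^*|Z)$. This gives $\sigma_p\ge\rho_p-\rho'_p$ with the properties
stated there. Let $p\in\cB_P$ be uniform and independent. Call the pair
$(Z,p)$ \emph{favorable} if $\|\rho_p\|\ge\frac1{16}$ and
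$\|\rho'_p\|\le Y^{-\beta/8}$. This event has probability at least
$\frac1{16}-o(1)$.

On a translate of a split plane, $F$ takes the form $x_1x_2+c$ in
suitable affine coordinates, so it has at least $p-1$ zeros. For a
favorable pair it follows that $\rho_p(\Omega_p-u)\ge1/(25p)$ for every
$u$. Call $u$ \emph{exceptional} if $\sigma_p(\Omega_p-u)<1/(50p)$. Then
$\rho'_p(\Omega_p-u)>1/(50p)$. A line $\ell$ whose direction is not a
zero of $F$ meets each translate of $\Omega_p$ in at most two points,
and so
\[
\sum_{u\in\ell}\rho'_p(\Omega_p-u)\le2\|\rho'_p\|.
\]
As $p\le2Y^2$, the number of exceptional points on $\ell$ is at most
$100pY^{-\beta/8}\le p^{1-\kappa}$. Thus the exceptional set is
$\kappa$-sparse.

Let $N_u$ count the leaves with $u+y_\lambda\in\Omega_p$. Given $Z$, we
have $\E N_u=L\sigma_p(\Omega_p-u)$. Lemma~\ref{lem:tree}, applied for
each value of $(t^*,t)$, gives $\E N_u^2\ll\E N_u$. By the
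Cauchy--Schwarz inequality, there is a constant $c_4>0$ such that each
nonexceptional $u$ is hit with conditional probability at least
$c_4L/p$.

\emph{Step 2: a sparse list of candidates.} Let $W$ consist of
$M:=\lceil C_3P(\log P)/L\rceil$ samples, drawn independently from the
conditional law of $(X,W_n(t))$ given $Z$. Let $\cL'_p$ be the set of
$u\in\F_p^d$ that are hit by at most $c_4ML/(2p)$ of them. Put
$\cL_p:=\cL'_p$ if this set is $\kappa$-sparse, and
$\cL_p:=\varnothing$ otherwise. These sets are determined by $W$.

By Chernoff's inequality, a given nonexceptional $u$ lies in $\cL'_p$
with conditional probability at most $\exp\{-c_4ML/(8p)\}$. This is at
most $p^{-d-1}$ if the constant $C_3$ is large. For a favorable pair,
therefore, $\cL_p=\cL'_p$ with conditional probability at least $1-1/p$.

By \eqref{eq:shift}, a sample hits the true residue $z_{t^*}\bmod p$
with probability at most $L(\PR(p\mid F(z_t))+Y_1^{-9})$. Apply Markov's
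inequality, average over $p$, and use \eqref{eq:fewzeros}. We find that
\[
\PR(z_{t^*}\bmod p\notin\cL'_p)\ll c_3+Y_1^{-7}.
\]
This probability is at most $\frac1{100}$ if $c_3$ is small. Altogether,
\[
\PR(z_{t^*}\bmod p\in\cL_p)\ge\tfrac1{16}-\tfrac1{100}-o(1)>\tfrac1{100}.
\]
Proposition~\ref{prop:top} now forces
$I(Z;W)\ge I(z_{t^*}\bmod Q_P;W)>\eta P$.

\emph{Step 3: the information in one sample.} By \eqref{eq:Qminus},
$H(Z^-)\le\eta P/2$. Since the samples are independent given $Z$, we
have
\[
\eta P/2\le I(Z;W\mid Z^-)\le M\,I\big(Z;X,W_n(t)\mid Z^-\big).
\]
Once $X$ is known, the residues of $z_t$ and of $z_{t^*}$ to any modulus
determine each other. Hence
\begin{align*}
H(X,W_n(t)\mid Z^-)&\le L\Psi(n,Q_P^-)+H(X),\\
H(X,W_n(t)\mid Z)&\ge L\Psi(n,Q_P^-Q_P)-H(X).
\end{align*}
By \eqref{eq:descent}, $H(X)\ll Y^{\gamma/2}$, whereas
$L\asymp Y^\gamma$. Combining these estimates gives
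\[
\Psi(n,Q_P^-)-\Psi(n,Q_P^-Q_P)\ge\frac{\eta P}{2ML}-O(Y^{-\gamma/2})
\gg\frac1{\log P}.
\]
The proposition follows on decreasing $c_3$ if necessary.
\end{proof}

\end{document}
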